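\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\ord}{{\rm ord}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\heading}[1]{\bigskip\bigskip\centerline{\bf #1}\nobreak\bigskip}
\begin{document}
\baselineskip=16pt

\title{Non-vanishing of Anticyclotomic $L$-values in Intervals of
Logarithmic Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\heading{0. Introduction}

In this paper, we prove that a newform of weight $k$ has many
anticyclotomic twists with nonzero central value in every interval of
about $\log k$ infinity types on which the root number is $+1$.

Let $N=N^+N^-$ be a product of coprime positive integers, where $N^-$
is squarefree and has an odd number of prime factors. Put
$$\psi=N^+\prod_{l|N^+}\Big(1+\frac1l\Big)\prod_{l|N^-}(l-1),$$
the products being over primes. Let $K\subset{\bf C}$ be an imaginary
quadratic field in which the primes dividing $N^+$ split and the
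primes dividing $N^-$ are inert. For an integer $m$, let $X_m$ be the
set of characters $\chi$ of
${\bf A}_K^\times/K^\times{\bf A}_{\bf Q}^\times$ which are unramified
at all finite places and satisfy $\chi_\infty(z)=(z/\bar z)^m$. We
call $m$ the infinity type. The cardinality of $X_m$ is the class
number $h_K$ if $\#{\cal O}_K^\times$ divides $2m$, and is zero
otherwise.

Let $f$ be a newform of even weight $k\geq4$ on $\Gamma_0(N)$. For
$\chi\in X_m$, let $L(s,f\times\chi)$ be the Rankin--Selberg
$L$-function, normalized to have center $1/2$. Its root number is $+1$
if $|m|<k/2$ and is $-1$ otherwise. One expects
$L(1/2,f\times\chi)$ to vanish only rarely in the first range. The
problem is to prove that a positive proportion of such values are
nonzero when $f$ is given and only $\chi$ varies.

For characters whose conductor is a growing power of a prime, this
problem was solved by Vatsal [Va], and in higher weight by Chida and
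Hsieh [CH]. Much less is known for unramified characters. For $f$ of
weight two and prime level, Michel and Venkatesh [MV] found a small
power of the discriminant of $K$ as a lower bound for the number of
class group characters with nonzero central value. Burungale and Tian
[BT] proved in much greater generality that the number of such
characters tends to infinity with the discriminant. In all these works
the infinity type is fixed.

We consider the weight aspect, where $K$ is fixed and $m$ varies. The
family then has about $k$ members, and their analytic conductors are
typically of size $k^4$. This is the same ratio as in [MV]. The method
of [MV] compares a first moment with an upper bound for the individual
values. It would fall short of a positive proportion even under the
Lindel\"of hypothesis. We obtain a positive proportion in every
subfamily of about $\log k$ consecutive infinity types.

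\bigskip
\noindent{\bf Theorem 0.1.} Let $p\nmid N$ be a prime inert in $K$,
and let $f$ be any newform of even weight $k\geq 4$ on $\Gamma_0(N)$.
Let $I$ be a set of consecutive integers in the range $|m|<k/2$, with
$$|I|\geq 16\,\psi\,(p+1)^3\big(1+\log_p(k-2)\big).$$
Then there are at least $|I|/(24(p+1)^2)$ integers $m\in I$ such that
$L(1/2,f\times\chi)\neq0$ for some $\chi\in X_m$.

\bigskip
For example, take $N=11$, $K={\bf Q}(\sqrt{-3})$ and $p=2$. Each $X_m$
has at most one element. Any such $I$ of length at least
$4320(1+\log_2k)$ contains at least $|I|/216$ types with nonzero
central value.

\bigskip
\noindent{\bf Remark.} There is no exceptional form and no exceptional
interval, and the bounds depend on $K$ only through $p$. We know of no
earlier result which produces even one nonzero value in each interval
of this length. We do not know whether the logarithm is necessary.
When $h_K>1$, the theorem does not specify which character in $X_m$
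gives the nonzero value.

\bigskip
Theorem 0.1 is deduced from a statement on binary forms. Let $n=k-2$,
fix a prime $p\nmid N$, and put
$$\rho=1+\log_pn.$$
Let $\Omega$ be an algebraic closure of ${\bf Q}_p$, with valuation
ring ${\cal O}$ and with $\ord(p)=1$. Fix an isomorphism of fields
$\Omega\cong{\bf C}$. Let $V$ be the space of homogeneous polynomials
of degree $n$ on $\Omega^2$. The group ${\rm PGL}_2(\Omega)$ acts on
$V$ by
$$(gP)(\xi)=\det(g)^{n/2}P(g^{-1}\xi).$$
Let $B$ be the definite quaternion algebra over ${\bf Q}$ of
discriminant $N^-$, and let $R$ be an Eichler order of level $N^+$ in
$B$. An isomorphism $R\otimes{\bf Z}_p\cong M_2({\bf Z}_p)$ makes
$B^\times$ act on $V$. A hat will denote the tensor product with
$\widehat{\bf Z}$. Let
$${\cal M}=\{\varphi:\widehat B^\times\to V\;|\;
\varphi(\beta gu)=\beta\varphi(g)\hbox{ for }\beta\in B^\times,\;
u\in\widehat R^\times\}$$
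be the space of quaternionic modular forms of weight $k$, and let
$T_p$ be its Hecke operator at $p$.

\bigskip
\noindent{\bf Theorem 0.2.} Let $\varphi\in{\cal M}$ be a nonzero
eigenvector of $T_p$.

(1) If $n>2\psi(p+1)^3\rho$, then $\varphi(g)\neq0$ for all
$g\in\widehat B^\times$.

(2) Suppose that ${\cal O}_K\subset R$ and that $p$ is inert in $K$.
Write $\varphi(1)=\sum_jc_jx^jy^{n-j}$ in coordinates $x,y$ which
diagonalize the action of $K$ on $\Omega^2$. Let
$I\subset\{0,\ldots,n\}$ be a set of consecutive integers with
$|I|\geq16\psi(p+1)^3\rho$. Then $c_j\neq0$ for at least
$|I|/(24(p+1)^2)$ indices $j\in I$.

\bigskip
The first part also bears on a conjecture of Hecke [H]. He expected
that the modular forms of weight two and prime level are spanned by the
theta series of the ideals of one maximal order. Eichler proved that
the theta series do span if all maximal orders are used, and extended
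this to higher weight (see [E]). For a single order the conjecture is
false, first in level $37$ ([P]). The obstruction is that quaternionic
eigenforms can have zeros. These zeros are studied in weight two by
Martin and Wiebe [MW]. Theorem 0.2 shows that the obstruction
disappears for prime $N$ once $k$ exceeds a constant multiple of
$N\log N$.

For a left ideal $J$ of $R$ and a harmonic homogeneous polynomial $H$
of degree $n$ on $B\otimes{\bf C}$, put
$$\theta(J,H)=\sum_{x\in J}H(x)\,q^{\nr(x)/\nr(J)},$$
where $\nr$ is the reduced norm.

\bigskip
\noindent{\bf Corollary 0.3.} Suppose $N^+=1$, and let $R$ be any
maximal order of $B$. If $n>2\psi(p+1)^3\rho$, then the series
$\theta(J,H)$ span $S_k^{\rm new}(\Gamma_0(N))$. For an odd prime $N$,
this holds whenever $k-2>54(N-1)(1+\log_2(k-2))$.

\bigskip
The proofs are $p$-adic. Each edge of the Bruhat--Tits tree gives two
lattices in the symmetric power $V$, with elementary divisors
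$1,p,\ldots,p^n$. They attach to each subspace of $V$ a number which
behaves like a ramification weight. At each vertex the sum of these
numbers is bounded by the degree of a Wronskian. This is a $p$-adic
form of the Pl\"ucker formula, and we use it much as Eisenbud and Harris
[EH] use that formula for limit linear series. The eigenvalue equation
forces the bound to be almost attained. A long run of mostly vanishing
coefficients would then give more ramification than is available.

The error term comes from the following form of an estimate of Dwork
and Robba [DR]. For $P\in\Omega[z]$, let $\nu(P)$ be the least order of
a coefficient of $P$. This is the Gauss valuation, and it extends to
$\Omega(z)$.

\bigskip
\noindent{\bf Lemma 0.4.} Let $U$ be a space of dimension $u\geq 1$ of
polynomials of degree at most $n$ over $\Omega$, and let
$P_1,\ldots,P_u$ be an ${\cal O}$-basis of $U\cap{\cal O}[z]$. Then
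$$\omega=\det\big(P_i^{(j)}/j!\big)_{1\leq i\leq u,\;0\leq j<u}$$
is nonzero, and $\nu(\omega)\leq u(u-1)\log_pn$.

\bigskip
Here is the plan. In \S1, we define the ramification weights and bound
their sum. In \S2, we apply this bound at all vertices of the tree and
prove Theorem 0.2 (1). In \S3, we prove Theorem 0.2 (2). Theorem 0.1 is
deduced in \S4, and Corollary 0.3 in \S5. The appendix contains a proof
of Lemma 0.4.

\heading{1. Elementary Divisors of a Space of Binary Forms}

Let $\Lambda\subset\Omega^2$ be a free ${\cal O}$-module of rank two.
For $P\in V$, let $\nu_\Lambda(P)$ be the least order of a coefficient
of $P$ in the coordinates given by a basis of $\Lambda$. It does not
depend on the basis. A {\it direction} at $\Lambda$ is a vector $\xi$
which belongs to a basis of $\Lambda$. Two directions are {\it
transverse} if together they form a basis. Put
$\Lambda_\xi={\cal O}\xi+p\Lambda$, and for $P\neq0$ put
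$$a_\xi(P)=\nu_{\Lambda_\xi}(P)-\nu_\Lambda(P).$$
If $\xi',\xi$ is a basis of $\Lambda$ and
$P(x\xi'+y\xi)=\sum_jc_jx^jy^{n-j}$, then
$$\nu_\Lambda(P)=\min_j\ord(c_j),\qquad
\nu_{\Lambda_\xi}(P)=\min_j(\ord(c_j)+j).$$
So $0\leq a_\xi(P)\leq n$, and $a_\xi(P)$ is at least the order of
vanishing of $P$ on the line $\Omega\xi$.

Let $U\subset V$ be a subspace of dimension $u$. Finitely generated
torsion-free modules over a valuation ring are free. Hence
$\{P\in U\,|\,\nu_\Lambda(P)\geq0\}$ is a direct summand of
$\{P\in V\,|\,\nu_\Lambda(P)\geq0\}$ and is free of rank $u$. The same
holds for $\Lambda_\xi$. By the elementary divisor theorem for valuation
rings, there are a basis $P_1,\ldots,P_u$ of $U$ and rational numbers
$a_1\geq\cdots\geq a_u\geq0$ such that
$$\nu_\Lambda\Big(\sum_ic_iP_i\Big)=\min_i\ord(c_i),\qquad
\nu_{\Lambda_\xi}\Big(\sum_ic_iP_i\Big)=\min_i(\ord(c_i)+a_i).$$
We say that this basis is {\it adapted} to $\xi$.

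The number $a_\xi(\sum c_iP_i)$ lies between the least and the greatest
$a_i$ for which $c_i\neq0$. Also, every subspace of $U$ of dimension
$i$ meets the span of $P_i,\ldots,P_u$. Therefore
$$a_i=\max_{W\subset U,\;\dim W=i}\;\;\min_{0\neq P\in W}a_\xi(P),
\eqno(1.1)$$
and the maximum is attained on the span of $P_1,\ldots,P_i$. We write
$a_i=a_i(U)$ and define
$$A_\xi(U)=a_1(U)+\cdots+a_u(U).$$
By (1.1), each $a_i(U)$ can only increase when $U$ is enlarged.

Now let $\beta\geq0$, and let $\Delta:V\to V$ be a linear map such that
$$a_\xi(P)>\beta\quad\Longrightarrow\quad\Delta P\neq0\ \hbox{ and }\
a_\xi(\Delta P)\geq a_\xi(P)-\beta.\eqno(1.2)$$
If $a_i(U)>\beta$, then $\Delta$ is injective on the span of
$P_1,\ldots,P_i$, and (1.1) gives $a_i(\Delta U)\geq a_i(U)-\beta$. Each
of the remaining $a_i(U)$ is at most $\beta$. We have proved the
following.

\bigskip
\noindent{\bf Proposition 1.1.} If $W\subset U$, then
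$A_\xi(W)\leq A_\xi(U)$. In particular $A_\xi(U)\geq a_\xi(P)$ for
every nonzero $P\in U$. If $\Delta$ satisfies (1.2), then
$$A_\xi(\Delta U)\geq A_\xi(U)-\beta\dim U.$$

\bigskip
Next let $\xi_1,\ldots,\xi_s$ be pairwise transverse directions at
$\Lambda$, and suppose $u\geq1$. The residue field of ${\cal O}$ is
infinite, so $\Lambda$ has a basis whose first vector is transverse to
every $\xi_i$. After multiplying the $\xi_i$ by units, we have
$\xi_i=(z_i,1)$ in this basis, where the $z_i\in{\cal O}$ have distinct
residues. Identify $P\in V$ with the polynomial $P(z,1)$. Then
$\nu_\Lambda$ is the Gauss valuation $\nu$, and $\nu_{\Lambda_{\xi_i}}$
is the restriction of the valuation
$$\nu_i(P)=\nu\big(P(z_i+pz)\big)$$
of $\Omega[z]$. Divided derivatives preserve ${\cal O}[z]$, so the chain
rule gives
$$\nu_i(P^{(j)}/j!)\geq\nu_i(P)-j.\eqno(1.3)$$

Let $\omega$ be the Wronskian in Lemma 0.4. Up to a unit of ${\cal O}$
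it is independent of the choice of the ${\cal O}$-basis. Computing it
with a basis adapted to $\xi_i$ and using (1.3), we get
$$\nu_i(\omega)\geq A_{\xi_i}(U)-\frac{u(u-1)}2.$$
Consider a linear factor $z-\alpha$. The difference
$\nu_i(z-\alpha)-\nu(z-\alpha)$ is zero if $\alpha\notin{\cal O}$, and is
$\min(1,\ord(z_i-\alpha))$ if $\alpha\in{\cal O}$. So it is at most $1$,
and it is nonzero for at most one $i$. Factoring $\omega$, we find
$$\sum_{i=1}^s\big(\nu_i(\omega)-\nu(\omega)\big)\leq\deg\omega\leq un.$$
Together with Lemma 0.4, these two inequalities bound
$\sum_iA_{\xi_i}(U)$ by $un+su(u-1)(\frac12+\log_pn)$. This gives the
following estimate, which is trivial when $u=0$.

\bigskip
\noindent{\bf Proposition 1.2.} For pairwise transverse directions
$\xi_1,\ldots,\xi_s$ at $\Lambda$ and any subspace $U\subset V$ of
dimension $u$, we have
$$\sum_{i=1}^sA_{\xi_i}(U)\leq un+su^2\rho.$$

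\heading{2. Eigenfunctions on the Bruhat--Tits Tree}

The vertices of the tree of ${\rm PGL}_2({\bf Q}_p)$ are the homothety
classes of ${\bf Z}_p$-lattices in ${\bf Q}_p^2$. We extend these
lattices to ${\cal O}$ without changing the notation. Let $v_0$ be the
class of ${\bf Z}_p^2$, and write $w\sim v$ if $v$ and $w$ are adjacent.

The $p+1$ neighbors of $v=[\Lambda]$ are the classes $w=[\Lambda_\xi]$
for $p+1$ pairwise transverse directions $\xi\in{\bf Q}_p^2$. We write
$a_{vw}$ and $A_{vw}$ for $a_\xi$ and $A_\xi$. They depend only on the
oriented edge. Since
$\nu_{g\Lambda}(gP)=\nu_\Lambda(P)+\frac n2\ord(\det g)$, we have
$$A_{gv,gw}(gU)=A_{vw}(U)\qquad(g\in{\rm GL}_2({\bf Q}_p)).$$
The opposite edge is given by $p\Lambda\subset\Lambda_\xi$, and
$\nu_{p\Lambda}=\nu_\Lambda+n$. So $a_{wv}=n-a_{vw}$. After rescaling and
reordering, a basis adapted to one orientation is adapted to the other.
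Therefore
$$A_{vw}(U)+A_{wv}(U)=n\dim U.\eqno(2.1)$$

Let $\Gamma=R[1/p]^\times/{\bf Z}[1/p]^\times$. We use the following
standard facts ([Vo], Chapters 11, 25 and 28). Strong approximation,
together with $\nr(\widehat R^\times)=\widehat{\bf Z}^\times$ and
$\nr(B^\times)={\bf Q}_{>0}$, gives
$$\widehat B^\times=B^\times\,{\rm SL}_2({\bf Q}_p)\,\widehat R^\times.$$
So the $\Gamma$-orbits of vertices correspond to the right ideal classes
of $R$, and each orbit contains a vertex at even distance from $v_0$.
The stabilizer of a vertex $v$ is the unit group of an order of $B$,
modulo $\pm1$. Its order $e(v)$ divides $12$. For a $\Gamma$-invariant
function $F$ on the vertices, put
$$\int F(v)=\sum_{v\bmod\Gamma}\frac{F(v)}{e(v)}.$$
Eichler's mass formula says that $\int1=\psi/12$. For a
$\Gamma$-invariant function $F$ on oriented edges, we have
$$\int\sum_{w\sim v}F(v,w)=\int\sum_{w\sim v}F(w,v).\eqno(2.2)$$
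Indeed, each side is the sum of $F$ over the orbits of oriented edges,
weighted by the inverse order of the stabilizer.

Let $\varphi\in{\cal M}$ be a nonzero eigenvector of $T_p$. Define
$\Phi(gv_0)=\varphi(g)$ for
$g\in{\rm GL}_2({\bf Q}_p)\subset\widehat B^\times$. Then
$$\Phi(\gamma v)=\gamma\Phi(v)\quad(\gamma\in\Gamma),\qquad
\sum_{w\sim v}\Phi(w)=c\,\Phi(v)$$
for a constant $c$. By strong approximation $\Phi$ is not identically
zero, and it has a zero if and only if $\varphi$ has one. Put
$$W_v=\Omega\,\Phi(v),\qquad W_{vw}=W_v+W_w,\qquad
U_v=W_v+\sum_{w\sim v}W_w,$$
and
$$\epsilon=\int\Big(\frac12\sum_{w\sim v}\dim W_{vw}-\dim U_v\Big).$$
Note that $24\epsilon$ is an integer.

We first bound $\epsilon$ from below. The comparison of a star with its
edges is similar to the one in the entropy inequality of Backhausz and
Szegedy [BS], with dimension in place of entropy. Put
$$d(v)=\dim W_v,\qquad b(v,w)=\dim(W_{vw}/W_v),\qquad
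r(v)=\max_{w\sim v}b(v,w).$$
These numbers are $0$ or $1$, and $b(v,w)\leq d(w)$. The images of the
vectors $\Phi(w)$ span $U_v/W_v$, and their sum is zero. Exactly
$\sum_wb(v,w)$ of these images are nonzero. Hence
$$\dim U_v\leq d(v)+\sum_{w\sim v}b(v,w)-r(v)\leq p+1.\eqno(2.3)$$
By (2.2) we have $(p+1)\int d(v)=\int\sum_{w\sim v}d(w)$. It follows
that
\begin{eqnarray*}
\epsilon&\geq&\int\Big(\frac{p-1}2\,d(v)-\frac12\sum_{w\sim v}b(v,w)
+r(v)\Big)\\
&=&\frac1{p+1}\int\sum_{w\sim v}\Big(\frac{p-1}2\big(d(w)-b(v,w)\big)
+\big(r(v)-b(v,w)\big)\Big).
\end{eqnarray*}
Every term in the last line is non-negative, so $\epsilon\geq0$.

Suppose $\epsilon=0$. Then $d(w)=b(v,w)=r(v)$ whenever $w\sim v$. Thus
$d$ has the same value at any two vertices at distance two. So it is
constant on the vertices at even distance from $v_0$, and hence on all
vertices by $\Gamma$-invariance. As $\Phi\neq0$, this constant is $1$.
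We conclude that
$$\epsilon\geq\frac1{24}\quad\hbox{if $\Phi$ has a zero.}\eqno(2.4)$$

To bound $\epsilon$ from above, put $E=(p+1)^3\rho$ and
$$\delta(v)=n\dim U_v-\sum_{w\sim v}A_{vw}(W_{vw}).$$
Since $W_{vw}\subset U_v$, Propositions 1.1 and 1.2 and (2.3) show that
$\delta(v)+E\geq0$ for every $v$. Since $W_{vw}=W_{wv}$, the identities
(2.1) and (2.2) give $\int\delta(v)=-n\epsilon$. Therefore
$$0\leq\int\big(\delta(v)+E\big)=\frac{\psi E}{12}-n\epsilon.$$
If $\Phi$ has a zero, then (2.4) gives $n\leq2\psi E$. In all cases each
term $(\delta(v)+E)/e(v)$ is at most $\psi E/12$, so that
$\delta(v)\leq(\psi-1)E$. Finally
$A_{vw}(U_v)\geq A_{vw}(W_{vw})$. We arrive at the following
proposition, whose first part is Theorem 0.2 (1).

\bigskip
\noindent{\bf Proposition 2.1.} Let $\varphi\in{\cal M}$ be a nonzero
eigenvector of $T_p$.

(1) If $n>2\psi(p+1)^3\rho$, then $\varphi$ has no zero.

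(2) For each vertex $v$, the space $U_v$ contains $\Phi(v)$, has
dimension at most $p+1$, and satisfies
$$\sum_{w\sim v}A_{vw}(U_v)\geq n\dim U_v-(\psi-1)(p+1)^3\rho.$$

\heading{3. The Coefficients in an Interval}

In this section, we assume that ${\cal O}_K\subset R$ and that $p$ is
inert in $K$. All directions are taken at $\Lambda={\cal O}^2$.

A generator of the ring ${\cal O}_K$ acts on ${\bf F}_p^2$ with
irreducible characteristic polynomial. Its two eigenvalues are therefore
distinct in the residue field of ${\cal O}$, and ${\cal O}^2$ has a basis
of eigenvectors for $K$. There is no eigenvector in ${\bf F}_p^2$. So the
$p+1$ directions leading from $v_0$ to its neighbors are transverse to
both basis vectors.

We use the coordinates $x,y$ of this basis, and identify $P\in V$ with
$P(z,1)$. Any other coordinates diagonalizing $K$ differ from these by
scaling and interchange, which does not affect Theorem 0.2 (2). Denote
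the directions $(0,1)$ and $(1,0)$ by $0$ and $\infty$. The $p+1$
directions of the tree can be written $\xi_i=(z_i,1)$, where each $z_i$
is a unit. We keep the valuations $\nu$ and $\nu_i$ of \S1.

Let $S$ be a subset of $\{0,\ldots,n\}$ with $t$ elements. The operator
$$\Delta=\prod_{h\in S}\Big(z\frac d{dz}-h\Big)$$
acts diagonally on the monomials of $V$, and it kills $z^j$ exactly when
$j\in S$. Put
$$\kappa=\max_{0\leq j\leq n}\ \sum_{h\in S,\;h\neq j}\ord(j-h),\qquad
\beta=t+\kappa+\log_pn.$$

\bigskip
\noindent{\bf Lemma 3.1.} The operator $\Delta$ satisfies (1.2) with
this $\beta$ for each of the directions $\xi_i$.

\bigskip
\noindent{\bf Proof.} Normalize $P$ so that $\nu(P)=0$, and suppose that
$a=\nu_i(P)>\beta$. Since $z_i$ is a unit, we have $\nu_i(z)=0$. By (1.3),
each factor of $\Delta$ lowers $\nu_i$ by at most $1$. So
$\nu_i(\Delta P)\geq a-t$, and it is enough to show that
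$$\nu(\Delta P)\leq\kappa+\log_pn.$$
Choose $j$ such that the coefficient of $z^j$ in $P$ is a unit. If
$j\notin S$, the coefficient of $z^j$ in $\Delta P$ has order at most
$\kappa$, and we are done.

If $j\in S$, write $\Delta=(z\frac d{dz}-j)\Delta_j$ and
$\Delta_jP=c'z^j+Q$, where $Q$ has no term in $z^j$. Then
$$\nu_i(c'z^j)=\ord(c')\leq\kappa<a-t\leq\nu_i(\Delta_jP).$$
This forces $\nu_i(Q)=\ord(c')$. Hence $\nu(Q)\leq\nu_i(Q)\leq\kappa$.
Now $\Delta P=(z\frac d{dz}-j)Q$ is obtained by multiplying each
coefficient of $Q$ by a nonzero integer of absolute value at most $n$.
The required bound follows.

\bigskip
Let $\varphi$ and $I=\{j_0,\ldots,j_1\}$ be as in Theorem 0.2 (2). Since
$n+1\geq|I|$, Proposition 2.1 (1) applies, and $P=\varphi(1)=\Phi(v_0)$ is
nonzero. Let $U=U_{v_0}$ and $u=\dim U$. Take
$$S=\{j\in I\;|\;c_j\neq0\}.$$
Our aim is a lower bound for $t=|S|$. We can write
$$\Delta P=P_-+P_+,$$
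where $P_-$ involves only exponents less than $j_0$, and $P_+$ involves
only exponents greater than $j_1$. Put
$$U'=\Delta U+\Omega P_-+\Omega P_+.$$
As $P_-+P_+\in\Delta U$, we have $\dim U'\leq u+1\leq p+2$. Proposition
1.1, Lemma 3.1 and Proposition 2.1 (2) give
$$\sum_{i=1}^{p+1}A_{\xi_i}(U')\geq un-(\psi-1)(p+1)^3\rho-(p+1)^2\beta.
\eqno(3.1)$$
We claim that
$$A_0(U')+A_\infty(U')-n\dim U'\geq|I|-1-un.\eqno(3.2)$$
If $P_+\neq0$, it vanishes to order at least $j_1+1$ in the direction $0$.
So $A_0(U')\geq j_1+1\geq|I|$. If $P_-\neq0$, then likewise
$A_\infty(U')\geq n-j_0+1\geq|I|$. There are three cases.

(a) Both $P_-$ and $P_+$ are nonzero. Then
$A_0(U')+A_\infty(U')\geq n+|I|+1$ and $\dim U'\leq u+1$.

(b) Exactly one of them is nonzero. Then
$A_0(U')+A_\infty(U')\geq|I|$, and $U'=\Delta U$ has dimension at most $u$.

(c) Both are zero. Then $\Delta$ kills the nonzero element $P$ of $U$, so
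$\dim U'\leq u-1$. Also $n\geq|I|-1$.

\noindent In each case (3.2) follows.

Now apply Proposition 1.2 to $U'$ and the $p+3$ directions
$0,\infty,\xi_1,\ldots,\xi_{p+1}$. By (3.1) and (3.2), we obtain
$$|I|\leq1+(\psi-1)(p+1)^3\rho+(p+1)^2\beta+(p+3)(p+2)^2\rho.\eqno(3.3)$$

It remains to estimate $\beta$. Fix $0\leq j\leq n$ and $e\geq1$. The
number of $h\in S$ with $h\neq j$ and $p^e\,|\,j-h$ is at most $t$. It is
also at most $|I|p^{-e}+1$, and it is zero if $p^e>n$. Using the first
bound for $e\leq5$ and the other two for $e>5$, we get
$\kappa\leq5t+|I|p^{-5}+\log_pn$. Since $(p+1)^2\leq p^5/2$, this gives
$$(p+1)^2\beta\leq6(p+1)^2t+\frac{|I|}2+2(p+1)^2\log_pn.$$
For every $p\geq2$ we have $2(p+1)^2+(p+3)(p+2)^2\leq4(p+1)^3$. So (3.3)
implies
$$\frac{|I|}2\leq6(p+1)^2t+(\psi+3)(p+1)^3\rho.$$
The last term is at most $4\psi(p+1)^3\rho\leq|I|/4$. Thus we have the
following result, which is Theorem 0.2 (2).

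\bigskip
\noindent{\bf Theorem 3.2.} Let $\varphi\in{\cal M}$ be a nonzero
eigenvector of $T_p$, and write $\varphi(1)=\sum_jc_jx^jy^{n-j}$. For any
set $I\subset\{0,\ldots,n\}$ of consecutive integers with
$|I|\geq16\psi(p+1)^3\rho$, we have
$$\#\{j\in I\;|\;c_j\neq0\}\geq\frac{|I|}{24(p+1)^2}.$$

\heading{4. Central Values of Anticyclotomic Twists}

Through the isomorphism $\Omega\cong{\bf C}$, the embedding
$B\to M_2(\Omega)$ extends to $B\otimes{\bf R}$. This makes $V$ the
irreducible complex representation of
$(B\otimes{\bf R})^\times/{\bf R}^\times$ of dimension $n+1$. For
$\varphi\in{\cal M}$ and a linear form $\lambda$ on $V$, the function
$$F_{\varphi,\lambda}(g)=\lambda\big(g_\infty^{-1}\varphi(g_{\rm fin})\big)$$
is an automorphic form on $(B\otimes{\bf A}_{\bf Q})^\times$ with trivial
central character. We need three known results.

(i) The conditions on the primes dividing $N$ imply that ${\cal O}_K$
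embeds in some Eichler order of level $N^+$ in $B$ ([Vo], Chapter 30).

(ii) Let $f$ be a newform of weight $k$ on $\Gamma_0(N)$. By the
Jacquet--Langlands correspondence [JL], it has a transfer $\pi$ to
$B^\times$. There is a nonzero eigenvector $\varphi_f\in{\cal M}$ of
$T_p$ such that $F_{\varphi_f,\lambda}\in\pi$ for all $\lambda$.

(iii) Let $\chi$ be a character of the compact group
$G={\bf A}_K^\times/K^\times{\bf A}_{\bf Q}^\times$. If
$\int_GF(g)\chi(g)\,dg\neq0$ for some $F\in\pi$, then
$L(1/2,f\times\chi)\neq0$. This is a theorem of Waldspurger ([Wa],
Th\'eor\`eme 2).

We can now prove Theorem 0.1.

\bigskip
\noindent{\bf Theorem 4.1.} Let $p\nmid N$ be inert in $K$, and let $I$
be a set of at least $16\psi(p+1)^3\rho$ consecutive integers in the
range $|m|<k/2$. For every newform $f$ of weight $k$ on $\Gamma_0(N)$, we
have
$$\#\{m\in I\;|\;L(1/2,f\times\chi)\neq0\hbox{ for some }\chi\in X_m\}
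\geq\frac{|I|}{24(p+1)^2}.$$

\bigskip
\noindent{\bf Proof.} By (i) we may choose $R$ to contain ${\cal O}_K$.
Order the coordinates of \S3 so that $\alpha\in K$ acts on $\Omega^2$ as
${\rm diag}(\alpha,\bar\alpha)$. Then
$z\in(K\otimes{\bf R})^\times={\bf C}^\times$ multiplies $x^jy^{n-j}$ by
$(z/\bar z)^m$, where $m=n/2-j$. As $j$ runs from $0$ to $n$, the integer
$m$ runs over the range $|m|<k/2$.

Write $\varphi_f(1)=\sum_jc_jx^jy^{n-j}$. By Theorem 3.2, it suffices to
find a character $\chi\in X_m$ with nonzero central value whenever
$c_j\neq0$. Let $\lambda$ be the coefficient of $x^jy^{n-j}$, and let $F$
be the restriction of $F_{\varphi_f,\lambda}$ to $G$. It is continuous and
invariant under $\widehat{\cal O}_K^\times$, and it satisfies
$$F(gz)=(z/\bar z)^{-m}F(g)\quad(z\in{\bf C}^\times),\qquad
F(1)=c_j\neq0.$$
So $\int_GF(g)\chi(g)\,dg\neq0$ for some character $\chi$ of $G$. The
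transformation properties of $F$ force $\chi$ to be trivial on
$\widehat{\cal O}_K^\times$ and to have $\chi_\infty(z)=(z/\bar z)^m$.
Thus $\chi\in X_m$, and (iii) completes the proof.

\heading{5. Theta Series of One Maximal Order}

Suppose now that $N^+=1$, and let $R$ be any maximal order. Let
$g_1,\ldots,g_h$ represent
$B^\times\backslash\widehat B^\times/\widehat R^\times$. Put
$J_i=g_i\widehat R\cap B$, and let $R_i$ be the left order of $J_i$. The
$J_i$ represent the right ideal classes of $R$, and the $J_i^{-1}$
represent the left ideal classes. For $m\geq1$, the Hecke operator $T(m)$
on ${\cal M}$ is given by
$$(T(m)\varphi)(g)=m^{n/2}\sum_J\varphi(gg_J),$$
where $J=g_J\widehat R\cap B$ runs over the integral right ideals of
reduced norm $m$. By the Eichler--Jacquet--Langlands correspondence ([E],
[JL]; see also [M]), the forms $\varphi_f$ attached to the normalized
newforms $f=\sum a_m(f)q^m$ of weight $k$ and level $N$ are a basis of
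${\cal M}$, and $T(m)\varphi_f=a_m(f)\varphi_f$ for all $m$.

For $P\in V$ and a linear form $\lambda$ on $V$, put
$$H_{P,\lambda}(x)=\nr(x)^{n/2}\lambda(xP).$$
These matrix coefficients are harmonic homogeneous polynomials of degree
$n$ on $B\otimes{\bf C}$, and they span the space of all such polynomials
([E]). Define
$$\Theta(\varphi,\lambda)=\sum_{m\geq1}\lambda\big((T(m)\varphi)(1)\big)q^m.$$
An integral right ideal of norm $m$ has the form $xJ_i$ for a unique $i$.
Here $x\in J_i^{-1}$ satisfies $\nr(x)\nr(J_i)=m$, and is unique up to
right multiplication by $R_i^\times$. Hence
$$\Theta(\varphi,\lambda)=\sum_{i=1}^h
\frac{\nr(J_i)^{n/2}}{\#R_i^\times}\;
\theta\big(J_i^{-1},H_{\varphi(g_i),\lambda}\big).$$
Given $i$ and $P$, let $\varphi$ be supported on the class of $g_i$, with
$\varphi(g_i)=\sum_{u\in R_i^\times}uP$. The right side is then
$\nr(J_i)^{n/2}\theta(J_i^{-1},H_{P,\lambda})$. So the series
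$\theta(J,H)$ and the series $\Theta(\varphi,\lambda)$ have the same span.
On the other hand,
$$\Theta(\varphi_f,\lambda)=\lambda(\varphi_f(1))\,f.$$
The span is therefore that of the newforms $f$ with $\varphi_f(1)\neq0$.
Proposition 2.1 (1) now gives the following, which is Corollary 0.3.

\bigskip
\noindent{\bf Theorem 5.1.} If $n>2\psi(p+1)^3\rho$, then the theta series
$\theta(J,H)$ of the left ideals of $R$ span
$S_k^{\rm new}(\Gamma_0(N))$.

\bigskip
For an odd prime $N$, we have $\psi=N-1$ and we may take $p=2$. This gives
the numerical bound in Corollary 0.3.

\heading{6. Appendix}

We prove Lemma 0.4 by the induction of Dwork and Robba [DR]. Let
${\cal F}=\Omega(z)$, with the Gauss valuation $\nu$ and its valuation ring
${\cal O}_{\cal F}$. For a series $y=\sum_jy_jY^j\in{\cal F}[[Y]]$, put
$\mu_r(y)=\min_{0\leq j\leq r}\nu(y_j)$.

\bigskip
\noindent{\bf Proposition 6.1.} Let $g_1,\ldots,g_u\in{\cal F}$ be linearly
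independent over $\Omega$, and let $y$ be an ${\cal F}$-linear combination
of the Taylor series $g_i(z+Y)$. Then for all $r\geq1$,
$$\mu_r(y)\geq\mu_{u-1}(y)-(u-1)\log_pr.$$

\bigskip
\noindent{\bf Proof.} For a nonzero polynomial $g$ we have
$\nu(g^{(j)}/j!)\geq\nu(g)$. So $g(z+Y)/g(z)$ lies in
$1+Y{\cal O}_{\cal F}[[Y]]$. This set is a group, so the same holds for
every nonzero $g\in{\cal F}$. Multiplication by an element of this group
changes none of the $\mu_r$. Multiplying $y$ by $g_1(z)/g_1(z+Y)$ and
replacing $g_i$ by $g_i/g_1$, we may assume that $g_1=1$.

If $u=1$, then $y$ is constant in $Y$ and the assertion is clear. It is
also clear if $r<u$. Let $r\geq u\geq2$. The derivative $y'$ with respect
to $Y$ is a combination of $g_2'(z+Y),\ldots,g_u'(z+Y)$, and
$g_2',\ldots,g_u'$ are linearly independent over $\Omega$. By induction on
$u$,
$$\mu_{r-1}(y')\geq\mu_{u-2}(y')-(u-2)\log_pr
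\geq\mu_{u-1}(y)-(u-2)\log_pr.$$
For $1\leq j\leq r$ we have
$\nu(y_j)\geq\nu(jy_j)-\log_pr\geq\mu_{r-1}(y')-\log_pr$. Since also
$\nu(y_0)\geq\mu_{u-1}(y)$, the proposition follows.

\bigskip
Let $P_1,\ldots,P_u$ be as in Lemma 0.4, and let $M$ be the matrix
$(P_i^{(j)}/j!)$, so that $\omega=\det M$. For a row vector
$c=(c_i)\in{\cal F}^u$, consider
$$y=\sum_ic_iP_i(z+Y).$$
The $P_i$ are part of an ${\cal O}$-basis of the integral polynomials of
degree at most $n$, and $Y\mapsto Y-z$ is an automorphism of
${\cal O}_{\cal F}[Y]$. Hence $\mu_n(y)=\min_i\nu(c_i)$. The first $u$
coefficients of $y$ are the entries of $cM$. Proposition 6.1 with $r=n$
gives
$$\min_i\nu(c_i)\geq\min_j\nu\big((cM)_j\big)-(u-1)\log_pn.$$
Thus $M$ is invertible. Taking for $c$ a row of $M^{-1}$, we see that
every entry of $M^{-1}$ has valuation at least $-(u-1)\log_pn$. So
$\nu(\omega^{-1})\geq-u(u-1)\log_pn$, which proves Lemma 0.4.

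\bigskip
\bigskip
\noindent{\bf References}

\bigskip
\noindent [BS] \'A. Backhausz and B. Szegedy, {\it On large-girth regular
graphs and random processes on trees}, Random Structures Algorithms 53
(2018), 389-416.

\bigskip
\noindent [BT] A. Burungale and Y. Tian, {\it Horizontal non-vanishing of
Heegner points and toric periods}, Adv. Math. 362 (2020),
arXiv:1712.01465.

\bigskip
\noindent [CH] M. Chida and M.-L. Hsieh, {\it Special values of
anticyclotomic $L$-functions for modular forms}, J. Reine Angew. Math. 741
(2018), 87-131.

\bigskip
\noindent [DR] B. Dwork and P. Robba, {\it Effective $p$-adic bounds for
solutions of homogeneous linear differential equations}, Trans. Amer.
Math. Soc. 259 (1980), 559-577.

\bigskip
\noindent [E] M. Eichler, {\it The basis problem for modular forms and the
traces of the Hecke operators}, in Modular Functions of One Variable I,
75-151, Lecture Notes in Math. 320, Springer-Verlag 1973.

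\bigskip
\noindent [EH] D. Eisenbud and J. Harris, {\it Limit linear series: basic
theory}, Invent. Math. 85 (1986), 337-371.

\bigskip
\noindent [H] E. Hecke, {\it Analytische Arithmetik der positiven
quadratischen Formen}, Danske Vid. Selsk. Math.-Fys. Medd. 17 (1940),
no. 12.

\bigskip
\noindent [JL] H. Jacquet and R. P. Langlands, {\it Automorphic Forms on
${\rm GL}(2)$}, Lecture Notes in Math. 114, Springer-Verlag 1970.

\bigskip
\noindent [M] K. Martin, {\it The basis problem revisited}, Trans. Amer.
Math. Soc. 373 (2020), arXiv:1804.04234.

\bigskip
\noindent [MW] K. Martin and J. Wiebe, {\it Zeroes of quaternionic modular
forms and central $L$-values}, J. Number Theory 217 (2020),
arXiv:2001.03242.

\bigskip
\noindent [MV] P. Michel and A. Venkatesh, {\it Heegner points and
non-vanishing of Rankin/Selberg $L$-functions}, in Analytic Number Theory,
169-183, Clay Math. Proc. 7, Amer. Math. Soc. 2007.

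\bigskip
\noindent [P] A. Pizer, {\it A note on a conjecture of Hecke}, Pacific J.
Math. 79 (1978), 541-548.

\bigskip
\noindent [Va] V. Vatsal, {\it Uniform distribution of Heegner points},
Invent. Math. 148 (2002), 1-46.

\bigskip
\noindent [Vo] J. Voight, {\it Quaternion Algebras}, Graduate Texts in
Math. 288, Springer 2021.

\bigskip
\noindent [Wa] J.-L. Waldspurger, {\it Sur les valeurs de certaines
fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math.
54 (1985), 173-242.

\end{document}
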